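\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{conjecture}{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}
\renewcommand\thesubsection{\thesection.\Alph{subsection}}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
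\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Hom}{\operatorname{Hom}}

\title[Non-linearity of minimal rational tangents]{Non-linearity of minimal rational tangents and splitting of projective factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hwang and Mok conjectured that, on a Fano manifold of Picard number one other than projective space, a positive-dimensional variety of minimal rational tangents is never linear. We prove this when the fourth Betti number is one, and also when the second Chern character is nef. The first condition is optimal: for every positive dimension of the variety of minimal rational tangents there is a counterexample with fourth Betti number two. The proof rests on a splitting theorem. A simply connected projective manifold with nef second Chern character that contains an immersed $\PP^k$, $k\geq2$, with trivial normal bundle has $\PP^k$ as a direct factor.
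\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main results}

Since the work of Mori \cite{Mor79}, rational curves of minimal degree have been a basic tool for recognizing projective space. Let $X$ be a uniruled smooth complex projective variety. A covering family of rational curves on $X$ is \emph{minimal} if its members through a general point $x$ form a proper family. The tangent directions of these members form the \emph{variety of minimal rational tangents} $\cC_x$, a subvariety of the projective space of lines in $T_xX$. We call $\cC_x$ \emph{linear} if it is a union of linear subspaces.

The linear case is exceptional in the theory. The Cartan--Fubini extension theorem of Hwang and Mok \cite[Theorem~2]{HM04} assumes non-linearity, as do the rigidity theorems they deduce from it. They proposed that this assumption is almost automatic.

\begin{conjecture}[Hwang--Mok \cite{HM04}]
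Let $X$ be a Fano manifold of Picard number one which is not a projective space. Then, for every minimal family, $\cC_x$ is non-linear as soon as $\dim\cC_x>0$.
\end{conjecture}

By Araujo \cite{Ara06} and Hwang \cite{Hwa07}, if $\cC_x$ is linear of dimension $p$, then $X$ is covered by immersed copies of $\PP^{p+1}$ with trivial normal bundle. Hwang studied this configuration under the assumption $b_2(X)=b_4(X)=1$, first for deformations of maps onto $X$ \cite{Hwa07}, and then for bases of Lagrangian fibrations \cite{Hwa08}. He showed that for $p>0$ at least two of these projective spaces pass through the general point of any hypersurface \cite[Proposition~2.8]{Hwa08}. This sufficed for his applications, but left open whether the configuration exists. Some assumption is needed. The varieties of reductions of Iliev and Manivel \cite{IM05} are Fano manifolds of Picard number one, dimension $3a$ and index $a+1$, with three linear spaces $\PP^a$ through a general point. For $a=2,4,8$ they contradict the conjecture as stated.

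We prove the conjecture in Hwang's setting, and in a second setting introduced by de Jong and Starr \cite{dJS06a,dJS07}. The second Chern character $\ch_2(X)=\frac12(c_1(X)^2-2c_2(X))$ is called \emph{nef} if $\ch_2(X)\cdot S\geq0$ for every irreducible surface $S\subseteq X$.

\begin{theorem}[=Theorem~\ref{thm:nonlinear}]\label{thm:Main1}
Let $X$ be a Fano manifold of Picard number one which is not a projective space. Assume that $b_4(X)=1$, or that $\ch_2(X)$ is nef. Then, for every minimal family with $\dim\cC_x>0$, the variety $\cC_x$ is non-linear.
\end{theorem}

The bound on $b_4$ cannot be relaxed, whatever the dimension of $\cC_x$. The examples are classical varieties of linear spaces on cubic hypersurfaces.

\begin{theorem}[=Theorem~\ref{thm:examples}]\label{thm:Main2}
For every $p\geq1$ there is a Fano manifold with $b_2=1$ and $b_4=2$, together with a minimal family for which $\cC_x$ is linear of dimension $p$.
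\end{theorem}

Theorem~\ref{thm:Main1} comes from a structure theorem which requires neither the Fano condition nor any bound on the Picard number. In this paper, a \emph{$k$-plane} in $X$ means a morphism $\iota:\PP^k\to X$ with everywhere injective differential and with \emph{trivial normal bundle} $\iota^*T_X/T_{\PP^k}$. A \emph{$\PP^k$-bundle} is a smooth projective morphism with fibers $\PP^k$.

\begin{theorem}[=Theorem~\ref{thm:splitting}]\label{thm:Main3}
Let $X$ be a smooth complex projective variety with $\ch_2(X)$ nef, and let $\iota$ be a $k$-plane in $X$ with $k\geq2$.
\begin{enumerate}[(a)]
\item There are a finite \'etale cover $P\to X$ and a $\PP^k$-bundle $P\to M$ over a smooth projective variety such that $\iota$ lifts to the inclusion of a fiber. The pullback of $P\to M$ to any smooth projective curve is the projectivization of a semistable vector bundle.
\item If $X$ is simply connected, then $X\simeq\PP^k\times M$, and $\iota$ is a fiber of the second projection.
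\end{enumerate}
\end{theorem}

Hirzebruch surfaces have $\ch_2=0$, so (b) fails for $k=1$. For varieties that are given in advance as projectivized vector bundles, nefness of $\ch_2$ was examined in \cite{dJS06a}. The point of Theorem~\ref{thm:Main3} is to produce the bundle. A priori the $k$-planes may degenerate, and several of them may pass through a general point.

\subsection{Some special instances}\label{subsec:special}

Araujo and Castravet \cite{AC12} studied the minimal rational curves through a general point of a Fano manifold with positive or nef $\ch_2$. Linear families of such curves satisfy all of their numerical constraints. We determine the manifolds on which they occur.

\begin{corollary}[=Theorem~\ref{thm:special1}]\label{cor:1}
Let $X$ be a Fano manifold with $\ch_2(X)$ nef, having a minimal family for which $\cC_x$ is linear of dimension $p\geq1$. Then $X\simeq\PP^{p+1}\times M$. If $\ch_2(X)$ is positive on every surface, then $X\simeq\PP^{p+1}$.
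\end{corollary}

Thus a Fano manifold with positive $\ch_2$ has Picard number one in this case. We do not decide whether the same holds when $\cC_x$ is non-linear. Iterating Theorem~\ref{thm:Main3} characterizes products of projective spaces.

\begin{corollary}[=Theorem~\ref{thm:special2}]\label{cor:2}
Let $X$ be a simply connected smooth complex projective variety with $\ch_2(X)$ nef. For $1\leq i\leq r$, let $\iota_i$ be a $k_i$-plane in $X$ with $k_i\geq2$, and suppose that their lines have pairwise distinct classes in $X$. Then $X\simeq\PP^{k_1}\times\dots\times\PP^{k_r}\times Y$ for some $Y$.
\end{corollary}

\subsection{Strategy of proof}

The lines contained in the deformations of $\iota$ form an open subset of a space of stable maps, and this open set is fibered in Grassmannians. Let $\cF$ be the resulting foliation on the normalization of its closure. Our main computation is the formula
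\[
 -K_{\cF}\sim_\QQ L+2\Delta+E,
\]
where $L$ is the divisor class obtained by integrating $2\ch_2(X)$ over the curves, $\Delta$ is the divisor of reducible curves, and $E$ is effective. The moduli space may be very singular. To reach its singular locus we use the virtual canonical bundle, whose relation to $\ch_2$ is due to de Jong and Starr \cite{dJS06b,dJS07}, and the theorem of Araujo, Druel and Kov\'acs \cite{ADK08} on lifting derivations to the normalization.

When $L$ is nef, a theorem of Campana and P\u aun \cite{CP19} shows that $K_\cF+L$ has nonnegative degree. Hence $\Delta=0$, so the lines never break. An argument with ultrametric norms then shows that every degeneration of $k$-planes is again a morphism from $\PP^k$. A second use of nefness shows that this morphism is a $k$-plane. The family of $k$-planes is therefore proper, and its total space is an \'etale cover of $X$.

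\subsection{Structure of the paper}

Section~\ref{sec:prelim} sets up the moduli spaces and states the results that we quote. The formula for $K_\cF$ is proved in Section~\ref{sec:lines}, and Theorem~\ref{thm:Main3} in Section~\ref{sec:splitting}. Section~\ref{sec:vmrt} contains the proofs of Theorems~\ref{thm:Main1} and~\ref{thm:Main2}, and Section~\ref{sec:special} those of the two corollaries.

\section{Stable-map and positivity preliminaries}\label{sec:prelim}

Throughout, $X$ is a smooth complex projective variety of dimension $n$. The projectivization $\PP(V)$ parametrizes rank one quotients of $V$.

\subsection{Standard maps and the virtual canonical bundle}

Let $\cM=\overline{\cM}_{0,0}(X,\beta)$ be the proper Deligne--Mumford stack of genus zero stable maps of class $\beta$. Its coarse space is projective. Write $\pi:\cU\to\cM$ for the universal curve and $f:\cU\to X$ for the universal map. We keep these names after base change.

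The stack $\cM$ carries a perfect obstruction theory $\mathbb E$ \cite{BF97}. \'Etale locally, $\mathbb E$ is a complex of vector bundles in degrees $-1$ and $0$, and $h^0(\mathbb E)\simeq\Omega_\cM$. The \emph{virtual canonical bundle} is $\omega^{\mathrm{vir}}=\det\mathbb E$. In the rational Picard group,
\begin{equation}\label{eq:virtual}
 c_1(\omega^{\mathrm{vir}})=-c_1(R\pi_*f^*T_X)-2\Delta,
\end{equation}
where $\Delta$ is pulled back from the boundary divisor of the smooth stack of prestable curves; see \cite{dJS06b}. Indeed, the class of $\mathbb E^\vee$ is $R\pi_*f^*T_X-R\pi_*R\mathcal Hom(\Omega_\pi,\OO_\cU)$. By duality and the Riemann--Roch computation of Harris and Mumford \cite[\S2]{HaM82}, the second complex has first Chern class $13\lambda-2\Delta$, and the Hodge class $\lambda$ vanishes in genus zero.

A morphism $g:\PP^1\to X$ is \emph{standard} if
\[
 g^*T_X\simeq\OO(2)\oplus\OO(1)^{\oplus p}\oplus\OO^{\oplus(n-1-p)}.
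\]
Such a map is an immersion with normal bundle $N_g\simeq\OO(1)^{\oplus p}\oplus\OO^{\oplus(n-1-p)}$. It has no nontrivial automorphism, because it would ramify at a fixed point of one. Standard maps form a smooth open subscheme of $\cM$, with tangent spaces $H^0(N_g)$, on which $\mathbb E\simeq\Omega_\cM$.

\begin{setup}\label{setup}
Let $G\subseteq\cM$ be an irreducible open subscheme consisting of standard maps. Let $\cK$ be the normalization of its reduced closure, and let $\cK^\circ$ be the smooth locus of $\cK$. On $\cK$, the class $\Delta$ is an effective Cartier divisor whose support is the locus of maps with reducible domain. Let $\cD\subseteq T_{\cK^\circ}$ be the saturated subsheaf whose fiber at $[g]\in G$ is $H^0(\OO(1)^{\oplus p})\subseteq H^0(N_g)$. Finally, define a line bundle on $\cK$ by
\[
 \cL=\det R\pi_*f^*T_X\otimes\det R\pi_*f^*\Omega_X.
\]
\end{setup}

\begin{lemma}\label{lem:nef}
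If $\ch_2(X)$ is nef, then $\cL$ is nef.
\end{lemma}

\begin{proof}
Let $B\to\cK$ be a morphism from a smooth projective curve. Since $R\pi_*\OO_{\cU_B}=\OO_B$, Grothendieck--Riemann--Roch gives
\[
 \deg R\pi_*V=\int_{\cU_B}\Big(\ch_2(V)-\tfrac12c_1(V)\,c_1(\omega_\pi)\Big)
\]
for every vector bundle $V$ on $\cU_B$. Adding the formulas for $f^*T_X$ and its dual, we get $\deg_B\cL=2\ch_2(X)\cdot f_*[\cU_B]\geq0$.
\end{proof}

\subsection{The family of $k$-planes}

The following construction is well known; compare \cite[Proposition~2.4]{Hwa08}.

\begin{lemma}\label{lem:family}
Let $\iota$ be a $k$-plane in $X$. There are a smooth connected quasi-projective variety $M$, a $\PP^k$-bundle $\rho:P\to M$, and an \'etale morphism $e:P\to X$ with the following properties.
\begin{enumerate}[(i)]
\item One of the $k$-planes $e|_{P_m}$ is $\iota$.
\item A family of $k$-planes over a connected variety which contains one of the $e|_{P_m}$ is induced by a morphism to $M$.
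\item The Grassmann bundle $G\to M$ of lines in the fibers of $\rho$ is an open subscheme of $\cM$, where $\beta$ is the class of a line. It consists of standard maps with $p=k-1$, and $\cD|_G=T_{G/M}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A $k$-plane is the normalization of its image. Indeed, the induced map onto that normalization is unramified, hence \'etale, and it has degree one because $\chi(\OO_{\PP^k})=1$.

The $k$-planes form an open subscheme of $\Hom(\PP^k,X)$, which is smooth because $H^1(\iota^*T_X)=0$. The group $\mathrm{PGL}_{k+1}$ acts freely on it. The action is proper, since a family of $k$-planes over a discrete valuation ring is again the normalization of its image. So the quotient is a smooth separated algebraic space. Its connected components map injectively to Chow varieties of $X$, and are therefore quasi-projective. Let $M$ be the component of $\iota$ and let $P$ be the universal family. Then (i) and (ii) hold. The tangent space $T_mM$ is the space of sections of a trivial normal bundle, and so it maps isomorphically onto each fiber of that bundle. Thus $e$ is \'etale.

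A line in a fiber of $\rho$ consequently has the same normal bundle in $P$ as in $X$. Hence it is standard, the morphism $G\to\cM$ is \'etale, and $T_{G/M}$ corresponds to $\cD$. The small deformations of such a stable map with one point fixed sweep out a dense subset of $e(P_m)$, so the stable map determines $m$. Moreover, a general line of $P_m$ is determined by its image. Therefore $G\to\cM$ is generically injective, and hence an open immersion.
\end{proof}

\subsection{Derivations and relative canonical divisors}

We use the following two theorems.

\begin{theorem}[{\cite[Proposition~4.5]{ADK08}}]\label{thm:ADK}
Let $\nu:\widetilde U\to U$ be the normalization of an integral scheme of finite type over $\CC$, let $A$ be a line bundle on $U$, and let $N\geq1$. Every morphism $\Omega^N_U\to A$ extends to a morphism $\Omega^N_{\widetilde U}\to\nu^*A$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~3.4]{CP19}}]\label{thm:CP}
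Let $\varphi:Y\to Z$ be a surjective morphism with connected fibers between smooth projective varieties. Assume that $\varphi$ is smooth outside a simple normal crossing divisor of $Z$ whose preimage has simple normal crossings. Put $R(\varphi)=\sum(t_F-1)F$, where $F$ runs over the prime divisors that map onto divisors, and $t_F$ is the multiplicity of $F$ in $\varphi^*\varphi(F)$. Let $D$ be a simple normal crossing $\QQ$-divisor with coefficients in $[0,1]$ such that $K_Y+D$ is pseudoeffective. Then
\[
 K_{Y/Z}+D^{\mathrm{hor}}-R(\varphi)
\]
is pseudoeffective, where $D^{\mathrm{hor}}$ is the part of $D$ that dominates $Z$.
\end{theorem}

\begin{lemma}\label{lem:degree}
Let $K$ be a normal projective variety of dimension $N$, with an ample divisor $H$. Let $G\subseteq K$ be a dense open subset, and let $G\to M$ be a smooth proper morphism with connected positive-dimensional fibers onto a smooth quasi-projective variety. Denote by $\cF$ the induced foliation on $K$. If $L$ is a nef $\QQ$-Cartier divisor with $L|_{G_m}\equiv-K_{G_m}$ for general $m$, then
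\[
 (K_\cF+L)\cdot H^{N-1}\geq0.
\]
\end{lemma}

\begin{proof}
By flattening and resolution, there are a birational morphism $\mu:Y\to K$ and a birational model $\varphi:Y\to Z$ of $G\to M$ as in Theorem~\ref{thm:CP}, such that every divisor whose image in $Z$ has codimension at least two is $\mu$-exceptional. Then $\mu_*(K_{Y/Z}-R(\varphi))=K_\cF$; see \cite[Remark~3.3]{CP19}.

Let $A$ be an ample $\QQ$-divisor on $Y$. Choose $D_1\sim_\QQ\mu^*L+A$ to be a small multiple of a general very ample divisor. A general fiber of $\varphi$ maps birationally onto the smooth variety $G_m$, so $K_Y+D_1$ is big on it. Hence $K_Y+D_1+D_2$ is big if $D_2$ is the pullback of a general and sufficiently ample divisor on $Z$. Theorem~\ref{thm:CP}, applied to $D=D_1+D_2$, shows that $K_{Y/Z}-R(\varphi)+\mu^*L+A$ is pseudoeffective. Intersect with $\mu^*H^{N-1}$ and let $A$ tend to zero.
\end{proof}

\section{The second Chern character and degenerations of lines}\label{sec:lines}

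In this section we show that lines in $k$-planes cannot break.

\begin{theorem}\label{thm:unsplit}
Assume that $\ch_2(X)$ is nef. Let $\iota$ be a $k$-plane with $k\geq2$, and let $G\subseteq\cM$ be as in Lemma~\ref{lem:family}. Then every stable map in the closure of $G$ has domain $\PP^1$.
\end{theorem}

\subsection{A determinant formula for standard maps}

The next proposition holds for any family of standard maps, with no assumption on $\ch_2(X)$.

\begin{proposition}\label{prop:formula}
In Setup~\ref{setup} there is an effective divisor $E$ on $\cK^\circ$, disjoint from $G$, such that
\[
 c_1(\cD)\sim_\QQ c_1(\cL)+2\Delta+E.
\]
\end{proposition}

\begin{proof}
We may assume $N=\dim G\geq1$. We construct three effective divisors $E_1,E_2,E_3$ on $\cK^\circ$, all disjoint from $G$.

\emph{Step 1: the canonical class.} On an affine \'etale chart $U$ of $\cM$, represent $\mathbb E$ by a map of free sheaves $u:\mathbb E^{-1}\to\mathbb E^0$ of ranks $c$ and $c+N$. Exterior product with $\bigwedge^cu$ defines a morphism
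\[
 \bigwedge\nolimits^N\mathbb E^0\longrightarrow\det\mathbb E^0\otimes(\det\mathbb E^{-1})^{-1}=\omega^{\mathrm{vir}}|_U.
\]
It kills every product having a factor in the image of $u$. So it factors through $\bigwedge^N\operatorname{coker}u=\Omega^N_U$. Over $G$ it is the isomorphism induced by $\mathbb E\simeq\Omega_\cM$.

Let $U_0\subseteq U$ be an irreducible component of the reduced closure of the preimage of $G$. The schemes $U_0$ and $U$ agree at the generic point of $U_0$, so the kernel of $\Omega^N_U|_{U_0}\to\Omega^N_{U_0}$ is torsion. We obtain a morphism $\Omega^N_{U_0}\to\omega^{\mathrm{vir}}|_{U_0}$, and by Theorem~\ref{thm:ADK} it extends to the normalization of $U_0$. These normalizations form an \'etale cover of $\cK$. Hence the isomorphism $\omega_G\simeq\omega^{\mathrm{vir}}|_G$ extends to a morphism $\omega_{\cK^\circ}\to\omega^{\mathrm{vir}}|_{\cK^\circ}$. If $E_1$ is its zero divisor, then \eqref{eq:virtual} gives
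\begin{equation}\label{eq:step1}
 -K_{\cK^\circ}\sim_\QQ c_1(R\pi_*f^*T_X)+2\Delta+E_1.
\end{equation}

\emph{Step 2: the sheaf $\cW=\pi_*f^*\Omega_X$.} This sheaf is torsion free, and its fiber at $[g]\in G$ is $H^0(g^*\Omega_X)$. A section $w\in H^0(g^*\Omega_X)$ annihilates the positive part of $g^*T_X$, and its pairing with any element of $H^0(N_g)$ is a constant. This identifies $\cW|_G$ with the restriction of the annihilator $\cD^\perp\subseteq\Omega_{\cK^\circ}$.

\'Etale locally on $\cK^\circ$, the morphism $\pi$ has a section $\sigma$. The identification sends $w$ to the image of $\sigma^*w$ under $(f\circ\sigma)^*\Omega_X\to\Omega_{\cK^\circ}$, so it has no poles outside $G$. As $\cD^\perp$ is saturated, we get an injection $\cW\to\cD^\perp$ on $\cK^\circ$ which is an isomorphism on $G$. Thus
\begin{equation}\label{eq:step2}
 c_1(\cD^\perp)=c_1(\cW)+E_2.
\end{equation}

\emph{Step 3: the sheaf $R^1\pi_*f^*\Omega_X$.} The differential $f^*\Omega_X\to\omega_\pi$ induces
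\[
 R^1\pi_*f^*\Omega_X\longrightarrow R^1\pi_*\omega_\pi=\OO_{\cK}.
\]
The functor $R^1\pi_*$ commutes with base change. At a stable map $g:C\to X$, this morphism is therefore dual to the map $H^0(\OO_C)\to H^0(g^*T_X\otimes\omega_C)$ sending $1$ to $dg$. We have $dg\neq0$, because $g$ is nonconstant on some component. So the morphism is surjective. On $G$ it is an isomorphism, since there $h^1(g^*\Omega_X)=1$. Its kernel is thus a torsion sheaf supported outside $G$, and
\begin{equation}\label{eq:step3}
 c_1(\cW)=c_1(R\pi_*f^*\Omega_X)+E_3.
\end{equation}

Finally, $c_1(\cD)=-K_{\cK^\circ}+c_1(\cD^\perp)$. Substituting \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3} proves the proposition with $E=E_1+E_2+E_3$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unsplit}}

\begin{proof}
Apply Setup~\ref{setup} to $G$. The coarse space $K$ of $\cK$ is a normal projective variety containing $G$ as an open subset. The class $c_1(\cL)$ descends to a $\QQ$-Cartier divisor $L$ on $K$, which is nef by Lemma~\ref{lem:nef}. The divisor $\Delta$ descends to an effective $\QQ$-divisor $\Delta_K$ with the same support.

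Let $\cF$ be the foliation on $K$ induced by $G\to M$. Away from a subset of codimension two, both $\cK$ and $K$ are smooth and $\cF$ is a subbundle of $T_K$. There the differential of $\cK\to K$ maps $\cD$ into the pullback of $\cF$, isomorphically over $G$, by Lemma~\ref{lem:family}(iii). Proposition~\ref{prop:formula} therefore gives
\begin{equation}\label{eq:KF}
 -K_\cF\sim_\QQ L+2\Delta_K+E'
\end{equation}
for an effective $\QQ$-divisor $E'$ disjoint from $G$.

The divisor $\Delta_K$ is also disjoint from $G$. So \eqref{eq:KF} shows that $L|_{G_m}\equiv-K_{G_m}$, and Lemma~\ref{lem:degree} applies. For an ample divisor $H$ on $K$ it yields
\[
 0\leq(K_\cF+L)\cdot H^{\dim K-1}=-(2\Delta_K+E')\cdot H^{\dim K-1}.
\]
Hence $\Delta_K=0$. The locus of reducible domains in $\cK$ is the support of the Cartier divisor $\Delta$, so it is empty.
\end{proof}

\section{Splitting of projective factors}\label{sec:splitting}

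We now pass from the lines to the $k$-planes themselves.

\begin{theorem}\label{thm:splitting}
Let $X$ be a smooth complex projective variety with $\ch_2(X)$ nef, and let $\iota$ be a $k$-plane in $X$ with $k\geq2$. Let $\rho:P\to M$ and $e:P\to X$ be as in Lemma~\ref{lem:family}.
\begin{enumerate}[(a)]
\item The variety $M$ is projective and $e$ is a finite \'etale cover. The pullback of $\rho$ to any smooth projective curve is the projectivization of a semistable vector bundle.
\item If $X$ is simply connected, then $X\simeq P\simeq\PP^k\times M$, and $\rho$ is the second projection.
\end{enumerate}
\end{theorem}

\subsection{Two lemmas on one-parameter families}

Let $\KK=\bigcup_m\CC((t^{1/m}))$ be the field of Puiseux series, with its $t$-adic absolute value, and let $R$ be its valuation ring. We say that a morphism $\PP^j_\KK\to X_\KK$ has \emph{good reduction} if, after a linear change of coordinates, it extends to a morphism $\PP^j_R\to X_R$.

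\begin{lemma}\label{lem:reduction}
Let $h:\PP^k_\KK\to X_\KK$ be a nonconstant morphism. If the restriction of $h$ to every line has good reduction, then so does $h$.
\end{lemma}

\begin{proof}
Embed $X$ in $\PP^s$. Write $h=(F_0:\dots:F_s)$, where the $F_i$ are forms of degree $a\geq1$ on $\KK^{k+1}$ with no common nonzero root. Put
\[
 \|v\|=\max_i|F_i(v)|^{1/a}.
\]
For $v\neq0$, let $\bar h(v)\in X(\CC)$ be the specialization of the point $h([v])$. Call a sequence $v_0,\dots,v_j$ \emph{orthonormal} if $\|\sum x_lv_l\|=\max|x_l|$ for all $x_l\in\KK$. As the residue field is $\CC$, this means exactly that the forms $F_i(\sum x_lv_l)$ have coefficients in $R$ and that their reductions have no common zero. So we must find an orthonormal basis of $\KK^{k+1}$.

By hypothesis, and after rescaling, every two-dimensional subspace has an orthonormal basis $u_0,u_1$. The point $\bar h(x_0u_0+x_1u_1)$ then depends only on the reduction of $(x_0:x_1)$. It follows that
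\begin{equation}\label{eq:orthogonal}
 \bar h(v)\neq\bar h(w)\quad\Longrightarrow\quad\|v+w\|=\max(\|v\|,\|w\|).
\end{equation}
Indeed, take $u_0,u_1$ in the span of $v$ and $w$. Rescaled to norm one, $v$ and $w$ are primitive vectors of the lattice $Ru_0\oplus Ru_1$ with independent reductions, so they form a basis of it.

Start with any $v_0$ of norm one. Suppose that $v_0,\dots,v_j$ is orthonormal and $j<k$. The reduced forms define a morphism $\PP^j\to X$, whose image $Z$ contains $\bar h(w)$ for every nonzero $w$ in the span of $v_0,\dots,v_j$. On the other hand, the set of all points $\bar h(v)$ is the special fiber of the closure of $h(\PP^k_\KK)$ in $X_R$. This fiber has dimension $k$, because $h$ is finite. We can therefore choose $v_{j+1}$ of norm one with $\bar h(v_{j+1})\notin Z$. By \eqref{eq:orthogonal}, the sequence $v_0,\dots,v_{j+1}$ is orthonormal. Induction finishes the proof.
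\end{proof}

\begin{lemma}\label{lem:curve}
Assume that $\ch_2(X)$ is nef. Let $V$ be a vector bundle of rank $k+1\geq3$ on a smooth projective curve $B$, and let $q:Y=\PP(V)\to B$ be the projection. Suppose that $h:Y\to X$ restricts to a $k$-plane on all but finitely many fibers of $q$. Then it restricts to a $k$-plane on every fiber, and $V$ is semistable.
\end{lemma}

\begin{proof}
Both assertions can be checked after a finite base change. After such a base change and a twist we may assume $\deg V=0$. Let $\xi=c_1(\OO_Y(1))$ and let $F$ be the class of a fiber. Define $\cN$ and $\cQ$ by the exact sequence
\begin{equation}\label{eq:four}
 0\longrightarrow\cN\longrightarrow h^*\Omega_X\longrightarrow\Omega_{Y/B}\longrightarrow\cQ\longrightarrow0.
\end{equation}
The morphism $h$ is nonconstant on every fiber, hence finite and generically immersive there. So $\cQ$ is supported in finitely many fibers, in codimension at least two in $Y$. The sheaf $\cN$ is reflexive of rank $n-k$. If $W=q_*\cN$, then $q^*W\to\cN$ is an isomorphism outside finitely many fibers. We call the fibers excluded here \emph{special}.

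It follows that $c_1(\cN)$ is numerically a multiple of $F$, and that
\[
 \ch_2(\cN)\equiv-\alpha\,\xi F,\qquad\ch_2(\cQ)\equiv\alpha'\,\xi F
\]
for rational numbers $\alpha,\alpha'$. The class $\ch_2(\cQ)$ is the codimension two cycle of $\cQ$. Thus $\alpha'\geq0$, with equality only if the support of $\cQ$ has codimension at least three. The Euler sequence and \eqref{eq:four} give
\begin{equation}\label{eq:ch2}
 2h^*\ch_2(X)\equiv(k+1)\xi^2-2(\alpha+\alpha')\,\xi F.
\end{equation}

\emph{Step 1: $\alpha\geq0$.} The sheaf $\cN$ is locally free outside a subset of codimension three, which lies in the special fibers. A general line in a special fiber avoids this subset. Choose a section of the Grassmann bundle of lines passing through one such line in each special fiber. It defines a ruled surface $\tau:S\to B$ in $Y$, with fibers $\ell_b$, along which $\cN$ is locally free.

Put $\cN'=\cN|_S\otimes\OO_Y(-1)$. Then $\tau_*\cN'=0$, and $R^1\tau_*\cN'$ has finite length. We have $\chi(\OO_Y(-1)|_S)=0$ and $F\cdot(\xi+\frac12K_S)=0$ on $S$. So Riemann--Roch gives $\chi(\cN')=\ch_2(\cN)\cdot S=-\alpha$, that is,
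\[
 \alpha=\operatorname{length}R^1\tau_*\cN'\geq0.
\]
If $\alpha=0$, then $H^1(\cN|_{\ell_b}(-1))=0$ for all $b$. Since $\cN|_{\ell_b}$ has degree zero, it is then trivial.

\emph{Step 2: $V$ is nef, and $\alpha=\alpha'=0$.} Let $V''$ be a rank two quotient of the pullback of $V$ to a finite cover of $B$. Evaluating \eqref{eq:ch2} on the surface $\PP(V'')$ gives $0\leq(k+1)\deg V''$.

Suppose that $V$ is not nef. After a finite base change it has a line bundle quotient $A$ with $\deg A<0$. The kernel $V'$ has rank $k$, and $\deg(V'\otimes A)=(k-1)\deg A<0$. So $V'\otimes A$ is not nef. After a further base change, $V'$ has a line bundle quotient $A'$ with $\deg A+\deg A'<0$. Then $V/\ker(V'\to A')$ is a rank two quotient of negative degree, a contradiction.

Thus $V$ is nef of degree zero, and in particular semistable. Now $\xi$ is nef and $\xi^{k+1}=0$. The class $\xi^{k-1}$ is a limit of effective $2$-cycles, and intersecting it with \eqref{eq:ch2} gives $\alpha+\alpha'\leq0$. Hence $\alpha=\alpha'=0$.

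\emph{Step 3: every fiber is a $k$-plane.} Fix $b\in B$ and $y\in\ell_b$. By Steps~1 and~2, $\cN$ is trivial on $\ell_b$, and hence on a general line of $Y_b$ through $y$. The sheaf $\cN|_{Y_b}$ is torsion free, since it injects into $h^*\Omega_X|_{Y_b}$. So a section of $\cN|_{Y_b}$ that vanishes at $y$ is zero. The map $W\otimes\CC(b)\to H^0(\cN|_{Y_b})$ is injective, as one sees by pushing forward $0\to\cN(-Y_b)\to\cN\to\cN|_{Y_b}\to0$. Therefore $q^*W\to\cN$ is an isomorphism at $y$.

This map of reflexive sheaves is now an isomorphism in codimension one, hence everywhere. Thus \eqref{eq:four} is a locally free resolution of $\cQ$ of length two. By the Auslander--Buchsbaum formula, every component of the support of $\cQ$ has codimension at most two. As $\alpha'=0$, we get $\cQ=0$. So $h$ is an immersion on each fiber $Y_b$, with trivial conormal bundle $(q^*W)|_{Y_b}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:splitting}}

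\begin{proof}
(a) Since $M$ is quasi-projective, it is projective provided that every morphism $B^\circ\to M$, defined on a dense open subset of a smooth projective curve $B$, extends to $B$. It is enough to extend it after a finite base change. By Tsen's theorem we may shrink $B^\circ$ so that the pullback of $P$ is $B^\circ\times\PP^k$. Let $h:B^\circ\times\PP^k\to X$ be the induced morphism.

Let $b\in B\setminus B^\circ$, with local parameter $t$, and regard $h$ as a morphism $\PP^k_\KK\to X_\KK$. A line in $\PP^k_\KK$ defines a $\KK$-point of $G$. By properness of $\cM$, this point extends to a stable map over some ring $\CC[[t^{1/m}]]$. By Theorem~\ref{thm:unsplit} its domain is smooth over that ring, and so it is a projective line. Hence $h$ has good reduction on every line. By Lemma~\ref{lem:reduction}, $h$ has good reduction, in a basis defined over some field $\CC((t^{1/m_b}))$.

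Choose a finite cover $B'\to B$ whose ramification indices over each $b\in B\setminus B^\circ$ are all divisible by $m_b$. The lattices spanned by these bases extend the trivial bundle to a projective bundle $\PP(V)\to B'$, on which $h$ is a morphism. By Lemma~\ref{lem:curve}, all of its fibers are $k$-planes. Lemma~\ref{lem:family}(ii) gives the required morphism $B'\to M$.

Thus $M$ and $P$ are projective, and the \'etale morphism $e$ is finite. The pullback of $\rho$ to any smooth projective curve is a projectivized vector bundle by Tsen's theorem. This vector bundle is semistable by Lemma~\ref{lem:curve}.

(b) If $X$ is simply connected, then $e$ is an isomorphism and $M$ is simply connected. Consider the bundle of Lie algebras $\mathfrak g=\rho_*T_{P/M}$. By (a), its pullback to any smooth projective curve is the bundle of traceless endomorphisms of a semistable bundle, so it is semistable of degree zero. Hence $\mathfrak g$ and $\mathfrak g^\vee$ are nef. By \cite[Theorem~1.18]{DPS94}, such a bundle is a successive extension of unitary flat bundles. These are trivial because $\pi_1(M)=1$, and the extensions split because $H^1(M,\OO_M)=0$. So $\mathfrak g$ is trivial.

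The Lie algebra $H^0(P,T_{P/M})$ therefore restricts isomorphically to $H^0(P_m,T_{P_m})\simeq\mathfrak{sl}_{k+1}$ for every $m$. Send a point of $P$ to the subalgebra of vector fields vanishing there. As $P$ is connected, this defines a morphism to a single conjugacy class of parabolic subalgebras. That class is a $\PP^k$, and the morphism is an isomorphism on each fiber of $\rho$. Hence $P\simeq\PP^k\times M$.
\end{proof}

\section{Linear varieties of minimal rational tangents in Picard number one}\label{sec:vmrt}

The link with $k$-planes is the following known fact.

\begin{lemma}[\cite{Ara06,Hwa07}]\label{lem:linear}
If $X$ has a minimal family for which $\cC_x$ is linear of dimension $p$, then $X$ contains a $(p+1)$-plane.
\end{lemma}

\begin{proof}
By \cite[Theorem~3.1]{Ara06}, there are a $\PP^{p+1}$-bundle $U\to T$ and a dominant generically finite morphism $U\to X$ under which the general members of the family are the images of lines in the fibers. We may assume that $T$ is smooth. Such a line has anticanonical degree $p+2$ both in $U$ and in $X$. So the ramification divisor has degree zero on a general fiber, and is disjoint from it. This fiber is a $(p+1)$-plane.
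\end{proof}

\begin{theorem}\label{thm:nonlinear}
Let $X$ be a Fano manifold of Picard number one which is not a projective space. Assume that $b_4(X)=1$, or that $\ch_2(X)$ is nef. Then, for every minimal family with $\dim\cC_x>0$, the variety $\cC_x$ is non-linear.
\end{theorem}

\begin{proof}
Otherwise Lemma~\ref{lem:linear} provides a $k$-plane $\iota$ with $k\geq2$. If $b_4(X)=1$, then $\ch_2(X)=cA^2$ in $H^4(X,\QQ)$, for an ample class $A$ and some $c\in\QQ$. As the normal bundle of $\iota$ is trivial,
\[
 \iota^*\ch_2(X)=\ch_2(\PP^k)=\tfrac{k+1}2\,c_1(\OO_{\PP^k}(1))^2.
\]
Since $k\geq2$, this forces $c>0$. So $\ch_2(X)$ is nef under either hypothesis. Fano manifolds are simply connected, and Theorem~\ref{thm:splitting} gives $X\simeq\PP^k\times M$. The Picard number is one, so $M$ is a point. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:examples}
Let $p\geq1$, and put $c=\binom{p+3}2$ and $N=c+p+1$. Let $X$ be the variety of $p$-dimensional linear subspaces of a general cubic hypersurface $Z\subset\PP^N$. Then $X$ is a Fano manifold with $b_2(X)=1$ and $b_4(X)=2$. It is covered by lines, and the corresponding variety $\cC_x$ is linear of dimension $p$.
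\end{theorem}

\begin{proof}
The variety $X$ is the zero locus of a general section of $\operatorname{Sym}^3\mathcal S^\vee$ on the Grassmannian $\mathbb G$ of $p$-dimensional linear subspaces of $\PP^N$, where $\mathcal S$ is the tautological bundle. Its expected dimension is $\delta=(p+1)(1+2c/3)\geq10$. By Debarre and Manivel \cite[Th\'eor\`emes~2.1 and~3.4]{DM98}, $X$ is smooth and connected of dimension $\delta$, and $H^i(\mathbb G,\QQ)\to H^i(X,\QQ)$ is bijective for $i<\min\{\delta,N-2p-1\}$. Here $N-2p-1=c-p\geq5$. So $b_2(X)=1$ and $b_4(X)=2$. Since $\det\operatorname{Sym}^3\mathcal S^\vee=\OO(c)$, adjunction gives $\omega_X^{-1}=\OO_X(p+2)$.

Fix $[\Lambda]\in X$. The linear spaces $\Lambda'\supset\Lambda$ of dimension $p+1$ form a $\PP^c$. The condition $\Lambda'\subset Z$ is the vanishing of the quadric residual to $\Lambda$ in $Z\cap\Lambda'$, which amounts to $c$ homogeneous equations of positive degree. So at least one such $\Lambda'$ lies in $Z$. Its hyperplanes form a linear space $\PP^{p+1}\subset X$ through $[\Lambda]$.

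Conversely, a line of $X$ through $[\Lambda]$ is a pencil of hyperplanes in some $\Lambda'$. The pencil sweeps out $\Lambda'$, so $\Lambda'\subset Z$, and the line lies in the associated $\PP^{p+1}$. For general $[\Lambda]$, all lines through $[\Lambda]$ are free. Their anticanonical degree is $p+2$, so they form a family of dimension $p$. Hence only finitely many $\Lambda'$ occur, and the tangent directions of the lines form a finite union of linear spaces $\PP^p$. A covering family of lines is proper, and therefore minimal.
\end{proof}

\section{Special characterizations}\label{sec:special}

It remains to prove the corollaries of Section~\ref{subsec:special}.

\begin{theorem}\label{thm:special1}
Let $X$ be a Fano manifold with $\ch_2(X)$ nef, having a minimal family for which $\cC_x$ is linear of dimension $p\geq1$. Then $X\simeq\PP^{p+1}\times M$. If $\ch_2(X)$ is positive on every surface, then $X\simeq\PP^{p+1}$.
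\end{theorem}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:linear} and Theorem~\ref{thm:splitting}(b). If $M$ contains a curve $C$, then $\ch_2(X)\cdot(\ell\times C)=0$ for any line $\ell\subset\PP^{p+1}$. This proves the second assertion.
\end{proof}

\begin{theorem}\label{thm:special2}
Let $X$ be a simply connected smooth complex projective variety with $\ch_2(X)$ nef. For $1\leq i\leq r$, let $\iota_i$ be a $k_i$-plane in $X$ with $k_i\geq2$, and suppose that their lines have pairwise distinct classes in $X$. Then $X\simeq\PP^{k_1}\times\dots\times\PP^{k_r}\times Y$ for some $Y$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:splitting}(b), $X\simeq\PP^{k_1}\times M$. The variety $M$ is simply connected, and $\ch_2(M)$ is nef because it is the restriction of $\ch_2(X)$ to a slice. For $i\geq2$ write $\iota_i=(a_i,b_i)$, so that
\[
 \iota_i^*T_X=a_i^*T_{\PP^{k_1}}\oplus b_i^*T_M.
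\]
Suppose that $a_i$ is nonconstant. Then it is finite, so $a_i^*T_{\PP^{k_1}}$ is ample and maps to zero in the trivial normal bundle of $\iota_i$. It is therefore a direct summand of $T_{\PP^{k_i}}$. The latter bundle is indecomposable, so the two are equal and $db_i=0$. Then $\iota_i$ is a fiber of $X\to M$, and its lines have the same class as those of $\iota_1$. This is excluded.

Hence $a_i$ is constant and $b_i$ is an immersion. Its normal bundle in $M$ is a direct summand of a trivial bundle, so it is trivial. The $b_i$ satisfy the hypotheses in $M$, and we conclude by induction on $r$.
\end{proof}

\end{document}
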